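\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\quand}{\quad\text{and}\quad}

\begin{document}

\title[Lyapunov exponents over partially hyperbolic maps]{Continuity of Lyapunov exponents over accessible partially hyperbolic maps}
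\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The center Lyapunov exponents of accessible, center bunched, volume-preserving diffeomorphisms with $2$-dimensional center are continuous in the $C^2$ topology. This proves a conjecture of Viana. More generally, the Lyapunov exponents of $\GL(2)$-cocycles with invariant holonomies are continuous over such maps, whatever the dimension of the center.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

Lyapunov exponents measure the rates at which nearby orbits move apart. Since the work of Pesin \cite{Pes}, much of the ergodic theory of conservative diffeomorphisms has been built on them: the positive exponents add up to the entropy, and systems without zero exponents share many features of Anosov maps. One would like to know whether this information survives a small perturbation of the system.

In the $C^1$ topology it usually does not. By the theorems of Ma\~n\'e, Bochi \cite{Bo02} and Bochi, Viana \cite{BV}, continuity forces the Oseledets splitting to be dominated or trivial. For partially hyperbolic symplectic maps, an arbitrarily $C^1$-small perturbation makes the exponents along a center bundle with no domination vanish (Bochi \cite{Bo10}).

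The situation is better for products of matrices with enough independence. Furstenberg, Kifer \cite{FK} proved continuity for irreducible i.i.d.\ products. Irreducibility was removed by Bocker, Viana \cite{BoV} in dimension $2$, and by Avila, Eskin, Viana \cite{AEV} in all dimensions. Malheiro, Viana \cite{MV} treated $\GL(2)$-cocycles over Markov shifts, and Backes, Brown, Butler \cite{BBB} extended their theorem to $\GL(2)$-cocycles with invariant holonomies over subshifts of finite type.

All these results require a uniformly hyperbolic base, so they say nothing about the center exponents of a partially hyperbolic map. Viana conjectured that those exponents are continuous too, in the $C^r$ topology with $r\ge 2$, at every accessible symplectic diffeomorphism with $2$-dimensional center that satisfies certain pinching and bunching conditions. The conjecture and a volume-preserving version are stated in Liang, Marin, Yang \cite[Conjectures 1 and 2]{LMY1}. The corresponding problem for cocycles is raised in the introduction of \cite{AEV}.

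Liang, Marin, Yang \cite{LMY1,LMY2} proved that the continuity points contain an open and dense set, both for diffeomorphisms and for fiber-bunched cocycles. They show that a discontinuity point carries a continuous line field invariant under the holonomies, and then destroy this line field by a perturbation. Very recently Carrasco, Obata, Saghin, Yang obtained continuity under a hypothesis of expansion on average, as reported in \cite{Coo}. Here we prove both conjectures, with no pinching condition: \emph{the center Lyapunov exponents are $C^2$-continuous at every accessible, center bunched, volume-preserving diffeomorphism with $2$-dimensional center.} See Theorems~\ref{t.A} and~\ref{t.B}.

As in \cite{MV}, at a discontinuity point a definite amount of mass stays close to an invariant direction that is a probabilistic repeller. That paper then uses the energy method, which originates in the work of Avila, Eskin, Viana (see \cite[Chapter 10]{LLE}). Pairs of orbits separate near the repeller, and so their energy, a decreasing function of the distance, is spent at a definite rate. The energy must therefore be supplied from outside. In \cite{MV} the supply is controlled by modifying a coupling. That works because all the components of the stationary measure vector give nearly the same weight to a neighborhood of the repeller. Over a partially hyperbolic map there is a component for each local stable leaf, and no such uniformity is available.

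Instead, we record a logarithmic analogue of the energy as a measure on the projective bundle. This measure has positive flux towards the repeller. It is nearly absolutely continuous along unstable leaves, and a coupling with backward orbits shows that the same holds along stable leaves. Blowing up the repeller, we obtain an invariant measure that is absolutely continuous along both foliations. By accessibility, such a measure lives over points that are typical for volume. Their orbits move away from the repeller, so the flux has the wrong sign. The use of accessibility is an adaptation to measures of the julienne argument of Burns, Wilkinson \cite{BW}.

Section~\ref{s.statement} contains the statements. Section~\ref{s.vectors} introduces measure vectors and the estimate that yields absolute continuity along leaves. In Section~\ref{s.invariant} we find the repeller, and in Section~\ref{s.repellers} we determine the sign of the flux near it. Section~\ref{s.proof} deduces the main results from Theorem~\ref{t.key}, which is proved in Sections~\ref{s.energy} and~\ref{s.blowup}.

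\section{Statement of main results}\label{s.statement}

Let $M$ be a closed connected manifold and $\mu$ be a probability measure with smooth positive density. A diffeomorphism $f:M\to M$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-zero bundles, a Riemannian metric, and positive continuous functions $\nu,\hat\nu,\gamma,\hat\gamma$ with $\nu,\hat\nu<1$ and
\begin{equation}\label{eq.ph}
\|Df v^s\|<\nu<\gamma<\|Df v^c\|<\hat\gamma^{-1}<\hat\nu^{-1}<\|Df v^u\|
\end{equation}
at every point, for all unit vectors $v^*\in E^*$. It is \emph{center bunched} if one can take $\nu,\hat\nu<\gamma\hat\gamma$. The bundles $E^s$ and $E^u$ are tangent to foliations $W^s$ and $W^u$, and $f$ is \emph{accessible} if any two points are joined by a path made of finitely many arcs in leaves of these foliations. For $*\in\{s,u\}$, we write $d^*$ for the leaf distance, $W^*(x,\rho)$ for the closed leaf ball, and $\Leb$ for the leaf volume.

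By \cite[Theorem 0.1]{BW}, every accessible center bunched $C^2$ diffeomorphism that preserves $\mu$ is ergodic. Let $\cB$ be the set of those with $\dim E^c=2$. It is $C^1$-open \cite{AV20} and $C^1$-dense \cite{DW} among the conservative center bunched $C^2$ diffeomorphisms with $2$-dimensional center. For $f\in\cB$, let $\lambda^c_+(f)\ge\lambda^c_-(f)$ be the Lyapunov exponents of $Df\mid E^c$. Maps close to $f$ are always endowed with the continuation of its splitting. We say that $f_k\to f$ \emph{boundedly} if $f_k\to f$ in the $C^1$ topology and the $f_k$ are $C^2$, with bounded $C^2$ norms.

\begin{maintheorem}\label{t.A}
If $f_k,f\in\cB$ and $f_k\to f$ boundedly, then $\lambda^c_\pm(f_k)\to\lambda^c_\pm(f)$. In particular, the functions $\lambda^c_\pm$ are continuous on $\cB$ for the $C^2$ topology.
\end{maintheorem}

The classes of maps in \cite[Conjectures 1 and 2]{LMY1} are contained in $\cB$, so both conjectures follow. By Pesin's formula, the entropy $h_\mu(f)$ is the sum of $\int\log|\det Df\mid E^u|\,d\mu$ and the positive center exponents. Hence:

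\begin{corollary}
For the $C^2$ topology on $\cB$, the entropy $h_\mu(f)$ is continuous and the set of maps with no zero Lyapunov exponent is open.
\end{corollary}

The second assertion was proved in \cite{LMY1} for symplectic maps satisfying their pinching and bunching conditions.

Now let $V$ be a continuous real or complex vector bundle of rank $2$ over $M$. We view it as a subbundle of some $M\times\RR^D$ or $M\times\CC^D$, with the induced norm. A \emph{cocycle with holonomies} over $f$ is a continuous family of isomorphisms $A(x):V_x\to V_{f(x)}$, together with isomorphisms $H^*_{x,y}:V_x\to V_y$, for $y\in W^*(x)$ and $*\in\{s,u\}$, such that
$$
H^*_{y,z}H^*_{x,y}=H^*_{x,z}\quand A(y)H^*_{x,y}=H^*_{f(x),f(y)}A(x),
$$
and $H^*_{x,y}$ is continuous on the set of pairs with $y\in W^*(x,1)$. Put $A^n(x)=A(f^{n-1}(x))\cdots A(x)$ and
$$
\lambda_\pm(A)=\pm\lim_n\frac1n\int\log\|A^n(x)^{\pm1}\|\,d\mu(x).
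$$
Cocycles $A_k$ over $f_k$ \emph{converge with holonomies} to $A$ if $A_k\to A$ uniformly, and $H^*_{k,x_k,y_k}\to H^*_{x,y}$ whenever $(x_k,y_k)\to(x,y)$ with $y_k\in W_k^*(x_k,1)$.

\begin{maintheorem}\label{t.B}
Let $f_k\to f$ boundedly, where all the maps preserve $\mu$ and $f$ is a partially hyperbolic, center bunched, accessible $C^2$ diffeomorphism. If $A_k$ converges with holonomies to $A$, then $\lambda_\pm(A_k)\to\lambda_\pm(A)$.
\end{maintheorem}

Here the center may have any dimension. Fiber-bunched H\"older cocycles have holonomies that vary continuously with the cocycle \cite[Section 3]{ASV}. So the exponents are continuous on the whole set of fiber-bunched $\GL(2)$-cocycles over $f$.

Accessibility cannot be replaced by ergodicity. Indeed, let $f$ be the product of a linear Anosov map by an irrational rotation. Cocycles that depend only on the circle coordinate have the identity as holonomy, and their exponents can be discontinuous \cite{Bo02}, even in the smooth topology \cite{WY}.

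We now fix the setting for the proof of Theorem~\ref{t.B}. After complexification, $V$ is complex. The sum $\lambda_++\lambda_-=\int\log|\det A|\,d\mu$ is continuous, and $\lambda(A)=(\lambda_+(A)-\lambda_-(A))/2$ is upper semi-continuous, by subadditivity. So, passing to a subsequence, it is enough to derive a contradiction from
\begin{equation}\label{eq.contradiction}
0\le\lim_k\lambda(A_k)<\lambda, \quad\text{where }\lambda=\lambda(A).
\end{equation}

We take a smooth metric for which $E^s,E^c,E^u$ are almost orthogonal. Then the bounds in \eqref{eq.ph} pass to the sums $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$ and to the quotients of $TM$ by these bundles. Discarding finitely many $k$, we may suppose that they hold for every $f_k$. We use the following classical facts (see \cite{HPS} and \cite[Chapter 11]{BDV}), which are uniform in $k$.
\begin{itemize}
\item The invariant bundles are H\"older. Local leaves are $C^1$ discs that depend continuously on the point and converge as $k\to\infty$. We fix a small $R>0$ such that $d^*\le 2d$ on leaf balls of radius $4R$.
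\item The conditional measures of $\mu$ on local stable or unstable leaves have densities with respect to $\Leb$, and the ratio between two values of such a density is bounded.
\end{itemize}
The letter $C$ denotes constants independent of $k$, which may change from line to line. We write $\theta(g)$ for $\int g\,d\theta$.

\section{Measure vectors}\label{s.vectors}

This section applies to $(f,A)$ and to each $(f_k,A_k)$, with the same constants. We omit the index $k$.

We use the same letter for a non-zero vector and the line it spans. Endow each fiber of $\PP(V)$ with the distance $d(u,v)=\|u\wedge v\|/(\|u\|\|v\|)$ and the normalized area $\ell_x$. For an isomorphism $B:V_x\to V_y$, put
$$
\Phi_B(v)=\log\frac{\|Bv\|}{\|v\|\,|\det B|^{1/2}}.
$$
Then
\begin{equation}\label{eq.mobius}
d(Bu,Bv)=d(u,v)\,e^{-\Phi_B(u)-\Phi_B(v)}
\quand
\int e^{-4\Phi_B}\,d\ell_x=1,
\end{equation}
the latter because $e^{-4\Phi_B}$ is the Jacobian of $B$ on the projective line.

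Let $F(x,v)=(f(x),A(x)v)$ be the projective cocycle and $\Phi(x,v)=\Phi_{A(x)}(v)$. The holonomies lift the two foliations to $\PP(V)$: for $\xi=(x,v)$, let
$$
W^*(\xi,\rho)=\{(y,H^*_{x,y}v): y\in W^*(x,\rho)\},
$$
with the distance and volume of $W^*(x,\rho)$. For a function $g\ge0$, define
\begin{equation}\label{eq.operators}
\cI^*_\rho g(\xi)=\int_{W^*(\xi,\rho)}g\,d\Leb
\quand
g^{\delta}(\xi)=\sup_{W^*(\xi,\delta)}g.
\end{equation}

A \emph{measure vector} is a measurable family $\eta=(\eta_x)_{x\in M}$ of probability measures on the fibers of $\PP(V)$. As in \cite{MV}, we write $\mu\ltimes\eta=\int\eta_x\,d\mu(x)$. We call $\eta$ \emph{$*$-regular}, with constant $K$, if
$$
(H^*_{x,y})_*\eta_x\le K\eta_y\quad\text{whenever } y\in W^*(x,1).
$$
For instance, $\ell$ is $u$-regular. The image of $\mu\ltimes\eta$ under $F$ is $\mu\ltimes\eta'$, with $\eta'_{f(x)}=A(x)_*\eta_x$. Since $f^{-1}$ contracts unstable leaves, this operation preserves $u$-regularity, with the same constant. Likewise, $F^{-1}$ preserves $s$-regularity.

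Our goal is to show that some regularity remains when orbits are stopped at arbitrary times, which may depend on their future. The next lemma is a form of the classical comparison between a sum of random variables and the sum of their conditional expectations (cf.\ Freedman \cite{Fre}).

\begin{lemma}\label{l.martingale}
Let $(\cF_n)_{n\ge0}$ be increasing $\sigma$-algebras in a probability space and let $l\ge1$. Let $1\ge w_0\ge w_1\ge\cdots\ge0$ be any random variables, with $w_n=0$ for large $n$. Let $0\le G_n\le1$ be $\cF_{n+l}$-measurable. Then each of the sums
$$
\sum_n\EE[w_nG_n]\quand\sum_n\EE\big[w_n\,\EE(G_n\mid\cF_n)\big]
$$
is at most twice the other plus $4l$.
\end{lemma}

\begin{proof}
Let $X_n=\EE(w_n\mid\cF_n)$ and $Y_n=\EE(w_n\mid\cF_{n+l})$. The two sums are $\sum\EE[Y_nG_n]$ and $\sum\EE[X_nG_n]$. We have $Y_n\ge X_{n+l}$ and, by Jensen's inequality, $\EE(\sqrt{Y_n}\mid\cF_n)\le\sqrt{X_n}\le1$. Therefore
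$$
\EE\big(\sqrt{X_n}-\sqrt{Y_n}\big)^2
=2\EE\Big[\sqrt{X_n}\big(\sqrt{X_n}-\EE(\sqrt{Y_n}\mid\cF_n)\big)\Big]
\le2\EE\big[\sqrt{X_n}-\sqrt{X_{n+l}}\big].
$$
The sum over $n$ is at most $2l$. To conclude, use $X\le2Y+2(\sqrt X-\sqrt Y)^2$ and the symmetric inequality.
\end{proof}

The $\sigma$-algebras will come from partitions like those of Ledrappier, Strelcyn \cite{LS}, taken at random. Cover $M$ by finitely many balls $B(p_i,R/16)$. Choose $\varrho$ uniformly in $[R/16,R/8]$, and let $\cP$ be the partition generated by the balls $B(p_i,\varrho)$. For $\xi=(x,v)$, define
$$
\cQ(\xi)=\{(y,w)\in W^u(\xi,R): f^{-j}(y)\in\cP(f^{-j}(x))\text{ for all }j\ge0\}.
$$
The elements of $\cP$ have diameter at most $R/4$, so $\cQ(\xi)\subset W^u(\xi,R/2)$. It follows that $\cQ$ is a measurable partition of $\PP(V)$. It is refined by $F^{-1}\cQ$. A given set of diameter $t$ is cut by $\cP$ with probability at most $Ct$. Summing over the backward iterates of a leaf ball, we get
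\begin{equation}\label{eq.cut}
\operatorname{Prob}\{\varrho: W^u(\xi,\rho)\not\subset\cQ(\xi)\}\le C\rho
\quad\text{for all $\xi$ and all $\rho\le R$.}
\end{equation}
Fix $r\in(0,R)$ such that this probability is at most $1/2$ for $\rho=r$, and such that the same is true for $f^{-1}$ and $W^s$.

We say that a finite measure $\theta$ on $\PP(V)$ is \emph{$*$-homogeneous with defect $a$} if
\begin{equation}\label{eq.defect}
\theta(\cI^*_rg)\le C\,\theta(g^\delta)+aC_\delta
\quand
\theta(g)\le C\,\theta(\cI^*_Rg^\delta)+aC_\delta
\end{equation}
for every continuous $g:\PP(V)\to[0,1]$ and every $\delta\in(0,r)$. Here $C$ and $C_\delta$ are the constants given by the next proposition, for one value of $K$ large enough for all our applications. Note that defects add up when measures are added.

\begin{proposition}\label{p.stopped}
Let $\eta$ be $u$-regular with constant $K$. Let $a\ge w_0\ge w_1\ge\cdots\ge0$ be measurable functions on $\PP(V)$, with $w_n=0$ for large $n$. Then
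$$
\theta=\sum_{n\ge0}F^n_*\big(w_n\,(\mu\ltimes\eta)\big)
$$
satisfies \eqref{eq.defect} for $*=u$, where $C$ depends only on $K$, and $C_\delta$ only on $K$ and $\delta$. The same holds with $s$ and $F^{-1}$ in place of $u$ and $F$.
\end{proposition}

\begin{proof}
We may take $a=1$. Over a local unstable leaf, trivialize $\PP(V)$ by the holonomy. By regularity, the conditional measure of $F^n_*(\mu\ltimes\eta)$ over that leaf is within a bounded factor of the product of normalized leaf volume by a measure on the fiber. By \eqref{eq.cut} and Fubini, for almost every $\varrho$, almost every element of $\cQ$ has positive leaf volume. For such $\varrho$, the conditional measures of $F^n_*(\mu\ltimes\eta)$ on the elements of $\cQ$ are thus within a bounded factor of normalized leaf volume, uniformly in $n$ and $\varrho$.

We apply Lemma~\ref{l.martingale} to the probability $\mu\ltimes\eta$, with $\cF_n$ the $\sigma$-algebra of $F^{-n}\cQ$. Choose $l$ such that the elements of $F^{-l}\cQ$ have leaf diameter at most $\delta$. Let $Z$ be the set of $\xi$ such that $W^u(\xi,r)\subset\cQ(\xi)$.

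First take $G_n=\EE(g\circ F^n\mid\cF_{n+l})$. Then $G_n\le g^\delta\circ F^n$ and $\EE(G_n\mid\cF_n)\ge C^{-1}(\one_Z\,\cI^u_rg)\circ F^n$. So,
$$
C^{-1}\theta(\one_Z\,\cI^u_rg)\le2\theta(g^\delta)+4l.
$$

Next, let $v_0>0$ be a lower bound for the volume of leaf balls of radius $r$, and let $Z'\supset Z$ be the union of the elements of $\cQ$ with volume at least $v_0$. Take $G_n=(\one_{Z'}\circ F^n)\,\EE(g^\delta\circ F^n\mid\cF_{n+l})$. Then $G_n\ge(\one_Z\,g)\circ F^n$ and $\EE(G_n\mid\cF_n)\le C(\cI^u_Rg^\delta)\circ F^n$. So,
$$
\theta(\one_Z\,g)\le2C\,\theta(\cI^u_Rg^\delta)+4l.
$$

The measure $\theta$ does not depend on $\varrho$, and each point belongs to $Z$ with probability at least $1/2$. Averaging the two inequalities over $\varrho$ gives \eqref{eq.defect}.
\end{proof}

\section{Invariant subspaces}\label{s.invariant}

Choose $N_k\ge k$ such that
$$
\frac1{N_k}\int\log\frac{\|A_k^{N_k}\|}{|\det A_k^{N_k}|^{1/2}}\,d\mu\le\lambda(A_k)+\frac1k,
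\quad\text{and let}\quad
m_k=\frac1{N_k}\sum_{n=0}^{N_k-1}(F_k^n)_*(\mu\ltimes\ell).
$$
Then $m_k(\Phi_k)\le\lambda(A_k)+1/k$. Passing to a subsequence, we may suppose that $m_k$ converges to a probability measure $m$. It is $F$-invariant and projects to $\mu$. By \eqref{eq.contradiction}, it satisfies $m(\Phi)<\lambda$.

The following description of discontinuity points is essentially that of \cite[Section 6]{AV10} and \cite[Section 4]{LMY1}.

\begin{proposition}\label{p.L}
Assume \eqref{eq.contradiction}. There are $\kappa>0$ and a continuous section $x\mapsto L_x$ of $\PP(V)$, invariant under $A$, $H^s$ and $H^u$, such that
$$
\int\Phi(x,L_x)\,d\mu(x)=-\lambda
$$
and the restriction of $m$ to the graph of $L$ projects to $\kappa\mu$.
\end{proposition}

We need a theorem of Avila, Santamaria, Viana, which we state only for the bundle $\PP(V)$. A measurable section $L$ is \emph{essentially $*$-invariant} if there is a set of full measure such that $H^*_{x,y}L_x=L_y$ for all $x,y$ in that set with $y\in W^*(x)$.

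\begin{theorem}[{\cite[Theorem D]{ASV}}]\label{t.ASV}
Let $f$ be a volume-preserving, partially hyperbolic, center bunched, accessible $C^2$ diffeomorphism. Every section that is essentially $s$-invariant and essentially $u$-invariant coincides almost everywhere with a continuous section invariant under both holonomies.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{p.L}]
Since $\lambda>0$, there is an Oseledets splitting $V_x=E^+_x\oplus E^-_x$ on an invariant set of full measure. The line $E^-$ is determined by forward growth rates, so it is essentially $s$-invariant. Similarly, $E^+$ is essentially $u$-invariant.

Let $m_\pm$ be the lifts of $\mu$ to the graphs of $E^\pm$, so that $m_\pm(\Phi)=\pm\lambda$. Off these graphs, the forward and backward time averages of $\Phi$ are $\lambda$ and $-\lambda$. Since the two averages agree $m$-almost everywhere, $m$ is carried by the graphs. By ergodicity, $m=\kappa m_-+(1-\kappa)m_+$, and $\kappa>0$ because $m(\Phi)<\lambda$.

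By Proposition~\ref{p.stopped}, the measure $m_k$ is $u$-homogeneous with defect $1/N_k$. Letting $k\to\infty$ and then $\delta\to0$, we find that $m(\cI^u_rg)\le Cm(g)$ for continuous $g\ge0$, and hence for Borel $g\ge0$. Take for $g$ the indicator function of the complement of the two graphs. It follows that $H^u_{x,y}E^-_x\in\{E^-_y,E^+_y\}$ for $\mu$-almost every $x$ and $\Leb$-almost every $y\in W^u(x,r)$. The value $E^+_y=H^u_{x,y}E^+_x$ is impossible.

Applying this at the backward iterates of $x$, we get a full measure set of points $x$ such that $H^u_{x,y}E^-_x=E^-_y$ for almost every $y$ in the whole leaf $W^u(x)$. Two such points in the same leaf can be compared through a common $y$. Thus $E^-$ is essentially $u$-invariant. Let $L$ be the section given by Theorem~\ref{t.ASV}. It is invariant under $A$ almost everywhere, and so everywhere.
\end{proof}

\section{Probabilistic repellers}\label{s.repellers}

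Near the graph of $L$ we use the coordinate $\tau(x,v)=-\log d(v,L_x)$. By \eqref{eq.mobius}, a linear map $B$ that preserves $L$ increases large values of $\tau$ by approximately $2\Phi_B(L)$. This leads to the following model. On $\hat M=M\times\RR$, let
$$
\hat F(x,t)=(f(x),t+\varphi(x)),\qquad\varphi(x)=2\Phi(x,L_x),
$$
and define lifted leaves by
$$
W^*((x,t),\rho)=\big\{\big(y,t+2\Phi_{H^*_{x,y}}(L_x)\big):y\in W^*(x,\rho)\big\}.
$$
The operators $\cI^*_\rho$ are defined on $\hat M$ as in \eqref{eq.operators}. The graph of $L$ corresponds to $t=+\infty$. It is a repeller in the sense that $\mu(\varphi)=-2\lambda<0$. Call $x\in M$ \emph{typical} if the second coordinate of $\hat F^n(x,0)$ goes to $\mp\infty$ as $n\to\pm\infty$. By the ergodic theorem, $\mu$-almost every point is typical.

A Radon measure $\hat\omega$ on $\hat M$ is \emph{homogeneous} if there is $C$ such that
\begin{equation}\label{eq.homogeneous}
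\hat\omega(\cI^*_rg)\le C\,\hat\omega(g)\quand\hat\omega(g)\le C\,\hat\omega(\cI^*_Rg)
\end{equation}
for both $*=s$ and $*=u$ and all Borel $g\ge0$. These are inequalities between Radon measures, so it is enough to test them on continuous functions with compact support.

Fix a continuous non-decreasing function $\chi$ with $\chi(t)=0$ for $t\le0$ and $\chi(t)=1$ for $t\ge1$, and regard it as a function on $\hat M$. Then $\chi\circ\hat F-\chi$ has compact support. Its integral is the \emph{flux} of $\hat\omega$ towards the repeller.

\begin{proposition}\label{p.flux}
If $\hat\omega\neq0$ is a homogeneous $\hat F$-invariant Radon measure, then $\hat\omega(\chi\circ\hat F-\chi)<0$.
\end{proposition}

The main point is that $\hat\omega$ projects to an absolutely continuous measure on $M$. To prove this we compare the measures of small balls centered on the same stable leaf. As in \cite{BW}, we first make the balls thin in the unstable direction. We use dynamical balls with varying radii for that purpose, so that no center foliation, true or fake, is needed.

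By center bunching, there is a continuous function $\sigma$ with
$$
\max\{\nu/\gamma,\hat\nu\}<\sigma<\min\{\hat\gamma,1\}.
$$
Note that $\gamma\sigma<1$. Fix $x\in M$ and $n\ge1$. Write $x_j=f^j(x)$ and $\sigma_j=\sigma(x_0)\cdots\sigma(x_{j-1})$, and define $\nu_j$ and $\gamma_j$ in the same way. Let $\rho_j=\sigma_n/\sigma_j$ and
$$
\Gamma(p,\beta)=\{z\in M: d(f^j(z),f^j(p))\le\beta\rho_j\text{ for }0\le j\le n\}.
$$
Finally, let $\Delta=|\det Df^n\mid E^u_x|$ and $d_*=\dim E^*$.

\begin{lemma}\label{l.julienne}
There are $\beta,c>0$ and $K>1$, independent of $x$ and $n$, with the following property. If $y\in W^s(x,\beta)$, then $\Gamma=\Gamma(x,\beta)$ and $\Gamma'=\Gamma(y,K\beta)$ satisfy:
\begin{enumerate}
\item[(a)] $\Leb(W^u(z,R)\cap\Gamma)\ge c/\Delta$ for every $z\in B(x,c\sigma_n)$;
\item[(b)] $\Leb(W^s(z,R)\cap\Gamma')\ge c\,\sigma_n^{d_s}$ for every $z\in\Gamma$;
\item[(c)] $\Leb(W^u(z,2R)\cap\Gamma')\le1/(c\Delta)$ for every $z\in\Gamma'$.
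\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $C$ and $K$ do not depend on $\beta$, which is taken small, and $c$ is chosen last. Since the inequalities \eqref{eq.ph} are strict, the rates at $x_j$ remain valid at all points within distance $CK\beta$ of $x_j$. Points $z\in\Gamma\cup\Gamma'$ satisfy $d(f^j(z),x_j)\le K\beta\rho_j+\beta\nu_j$. As $E^u$ is H\"older, the unstable Jacobian of $f^n$ at such points is within a bounded factor of $\Delta$.

(a) Take a narrow $Df^{-1}$-invariant cone field around $E^{cs}$, such that $Df$ expands its vectors by less than $\sigma(x_j)^{-1}$ near $x_j$. Let $D$ be a disc of dimension $\dim E^{cs}$ and radius $\beta$, centered at $x_n$ and tangent to the cones. If a curve in $f^{-n}(D)$ starts at $x$ and has length at most $\beta\rho_0/2$, then, by induction, its $j$-th iterate has length at most $\beta\rho_j/2$. In particular it does not reach the boundary. So $f^{-n}(D)$ contains a disc of radius $\beta\sigma_n/2$ around $x$, tangent to the cones and contained in $\Gamma(x,\beta/2)$.

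By transversality, for $z\in B(x,c\sigma_n)$ this disc meets $W^u(z,R/2)$ at some point $\bar z$. Since $\hat\nu<\sigma$, the set $f^{-n}(W^u(f^n(\bar z),\beta/2))$ is contained in $W^u(z,R)\cap\Gamma$. Its volume is at least $c/\Delta$.

(b) Use the exponential chart at each $x_j$. Write $f_j$ for the expression of $f$ in these charts, and $p_j$ for the coordinate of $f^j(p)$. The maps $f_j$ fix $0$ and have bounded second derivatives. We have $|y_j|\le\beta\nu_j$ and $|z_j|\le\beta\rho_j$. By transversality, there is $z'\in W^s(z,C\beta)$ with $z'_0\in z_0+y_0+E^{cu}_x$. Put
$$
e_j=z'_j-z_j-y_j=e_j^s+e_j^{cu}\in E^s_{x_j}\oplus E^{cu}_{x_j}.
$$
Then $e^s_0=0$ and $|e_j|\le C\beta\nu_j$. Moreover,
$$
\begin{aligned}
e_{j+1}&=\big[f_j(z_j+y_j+e_j)-f_j(z_j+y_j)\big]+\big[f_j(z_j+y_j)-f_j(z_j)-f_j(y_j)\big]\\
&=Df(x_j)e_j+O\big(\beta|e_j|+|y_j||z_j|\big).
\end{aligned}
$$
Let $b_j^s=|e_j^s|/\gamma_j$ and $b_j^{cu}=|e_j^{cu}|/\gamma_j$, and let $b$ be the largest of these numbers for $0\le j\le n$. There is $q<1$ such that $\|Df\mid E^s\|\le q\gamma$ and $\|(Df\mid E^{cu})^{-1}\|\le q/\gamma$. Since $\nu<\sigma\gamma$, we have $|y_j||z_j|/\gamma_j\le\beta^2\sigma_n$. Hence
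$$
\max\{b^s_{j+1},b^{cu}_j\}\le(q+C\beta)b+C\beta^2\sigma_n\quad\text{for }0\le j<n.
$$
The two remaining numbers are $b_0^s=0$ and $b_n^{cu}\le C\beta\nu_n/\gamma_n\le C\beta\sigma_n$. For small $\beta$, it follows that $b\le C\beta\sigma_n$. Thus $|e_j|\le C\beta\sigma_n\gamma_j\le C\beta\rho_j$.

As $z'_j-y_j=z_j+e_j$, this shows that $z'\in\Gamma(y,(K-1)\beta)$ for a suitable $K$. Then $W^s(z',\beta\sigma_n)$ is contained in $W^s(z,R)\cap\Gamma'$, which gives (b).

(c) Let $z,z'\in\Gamma'$ with $z'\in W^u(z,2R)$. We have $d(f^j(z),f^j(z'))\le2K\beta$ for $j\le n$. If $4K\beta\|Df\|\le R$, then by induction $d^u(f^j(z),f^j(z'))\le4K\beta$. So $f^n$ maps $W^u(z,2R)\cap\Gamma'$ into $W^u(f^n(z),R)$, and (c) follows from the bound on the Jacobian.
\end{proof}

\begin{lemma}\label{l.ac}
If $\hat\omega$ is homogeneous and $\mu(X)=0$, then $\hat\omega(X\times\RR)=0$.
\end{lemma}

\begin{proof}
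Define finite measures on $M$ by $\theta_T(X)=\hat\omega(X\times[-T,T])$. Let $T_0$ bound the variation of $t$ on lifted leaf balls of radius $R$. Suppose that $X,Y\subset M$ are Borel sets such that
$$
\Leb(W^*(z,2R)\cap X)\le a\quand\Leb(W^*(z,R)\cap Y)\ge b\quad\text{for all }z\in X.
$$
We claim that
\begin{equation}\label{eq.compare}
\theta_T(X)\le C\,\frac ab\,\theta_{T+T_0}(Y).
\end{equation}
Indeed, if $z\in W^*(p,R)$, then each of the balls of radius $R$ around $p$ and $z$ lies in the ball of radius $2R$ around the other point. Hence
$$
\cI^*_R\one_{X\times[-T,T]}\le\frac ab\,\cI^*_{2R}\one_{Y\times[-T-T_0,T+T_0]}.
$$
The operator $\cI^*_{2R}$ is bounded above by a constant times a fixed power of $\cI^*_r$. So \eqref{eq.compare} follows from \eqref{eq.homogeneous}.

Let $y\in W^s(x,\beta)$. Applying \eqref{eq.compare} three times, with parts (a), (b) and (c) of Lemma~\ref{l.julienne}, we get
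$$
\begin{aligned}
\theta_T(B(x,c\sigma_n))&\le C\sigma_n^{d_u}\Delta\,\theta_{T+T_0}(\Gamma)\le C\sigma_n^{d_u}\Delta\,\theta_{T+2T_0}(\Gamma')\\
&\le C\,\theta_{T+3T_0}(B(y,2K\beta\sigma_n))
\end{aligned}
$$
for every $n$. Let $M_0$ be the set of points at which every $\theta_T$ has finite upper density with respect to $\mu$. It has full $\mu$-measure. Since $\sigma_n\to0$ and $\sigma_{n+1}/\sigma_n$ is bounded from below, the last inequality shows that $y\in M_0$ implies $x\in M_0$. So $M_0$ is a union of stable leaves. The same argument for $f^{-1}$ shows that it is a union of unstable leaves. By accessibility, $M_0=M$. A non-zero singular measure has infinite density at some point, so every $\theta_T$ is absolutely continuous.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.flux}]
By Lemma~\ref{l.ac}, the measure $\hat\omega$ is carried by the points $(x,t)$ with $x$ typical. The orbit of such a point has a last element in $\{t\ge0\}$. Let $D$ be the set of those last elements. Its iterates form a partition modulo zero, so $\hat\omega(D)>0$ and
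$$
\hat\omega(\chi\circ\hat F-\chi)=\int_D\sum_{n=-\infty}^{\infty}\big(\chi\circ\hat F^{n+1}-\chi\circ\hat F^n\big)\,d\hat\omega=-\hat\omega(D)<0.\qedhere
$$
\end{proof}

\section{Proof of Theorems~\ref{t.A} and~\ref{t.B}}\label{s.proof}

In Sections~\ref{s.energy} and~\ref{s.blowup} we prove:

\begin{theorem}\label{t.key}
Assume \eqref{eq.contradiction}. Then there is a homogeneous $\hat F$-invariant Radon measure $\hat\omega\neq0$ on $\hat M$ such that $\hat\omega(\chi\circ\hat F-\chi)\ge0$.
\end{theorem}

This is incompatible with Proposition~\ref{p.flux}. Hence \eqref{eq.contradiction} cannot hold, and Theorem~\ref{t.B} follows.

For Theorem~\ref{t.A}, embed $M$ isometrically in some $\RR^D$. Let $V$ be the center bundle of $f$, and identify the center bundle of $f_k$ with $V$ by orthogonal projection. The derivatives then define cocycles $A_k\to A$ on $V$, and Theorem~\ref{t.A} follows from Theorem~\ref{t.B} and the next lemma. That center bunching suffices for the existence of holonomies is known (see Saghin \cite{Sag}). We give the argument because we need it for bounded convergence.

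\begin{lemma}
The cocycles $A_k$ and $A$ admit holonomies such that $A_k$ converges with holonomies to $A$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to treat stable holonomies. The estimates below involve only the rates \eqref{eq.ph}, the moduli of continuity of the bundles and the $C^2$ norm. So they are uniform in $k$, and we omit the index.

Let $G$ be $E^s$ or $E^{cs}$. The action of $Df^{-1}$ on the Grassmann bundle is Lipschitz, and by \eqref{eq.ph} it contracts the fibers near $G$. Thus there is $q<1$ such that
$$
\dist(G_x,G_y)\le q\dist(G_{f(x)},G_{f(y)})+Cd(x,y)
$$
for nearby points $x$ and $y$. Iterating, we see that $G$ is Lipschitz along stable leaves.

Let $N_x$ be the orthogonal complement of $E^s_x$ in $E^{cs}_x$, and let $P_x:\RR^D\to N_x$ be the orthogonal projection. Then $P_x$ and $B(x)=P_{f(x)}Df(x)\mid N_x$ are Lipschitz along stable leaves. The continuous family of isomorphisms $P_x\mid E^c_x$ conjugates $Df\mid E^c$ to $B$, so it is enough to construct holonomies for $B$.

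For $y$ in a small stable ball around $x$, let $H^n_{x,y}=B^n(y)^{-1}P_{f^n(y)}B^n(x)$. The Lipschitz property gives
$$
\|H^{n+1}_{x,y}-H^n_{x,y}\|\le C\|B^n(y)^{-1}\|\,\|B^n(x)\|\,d^s(f^n(x),f^n(y))\le C\frac{\nu_n}{\gamma_n\hat\gamma_n}\,d^s(x,y),
$$
where the products are taken along the orbit of $x$. The same bound holds for $\|H^n_{y,z}H^n_{x,y}-H^n_{x,z}\|$. By center bunching, $H^n_{x,y}$ converges at a uniform exponential rate. The limit satisfies the two holonomy relations, and the second relation extends it to whole leaves. Each $H^n_{x,y}$ is continuous in $(x,y)$ and converges as $k\to\infty$. By uniformity, the same is true of the limit.
\end{proof}

\section{Couplings and energy}\label{s.energy}

Fix $\vep\in(0,1)$ and let $U=\{(x,v):d(v,L_x)<\vep\}$. Since $L$ is continuous and invariant, for all large $k$ we have
\begin{equation}\label{eq.almost}
d(BL_x,L_y)\le\vep
\end{equation}
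whenever $B:V_x\to V_y$ is a value of $A_k$, the inverse of such a value, or a holonomy $H^*_{k,x,y}$ with $y\in W_k^*(x,1)$. Fix such a $k$ and write $N=N_k$. Let $\Phi_k^+$ and $\Phi_k^-$ be the positive and negative parts of $\Phi_k$.

\begin{proposition}\label{p.energy}
There are finite measures $\omega$ and $\omega'$ on $\PP(V)$ with the following properties, where $C$ is independent of $\vep$ and $k$.
\begin{enumerate}
\item[(a)] $|\omega(g\circ F_k-g)|\le C\sup|g|$ for every bounded Borel function $g$.
\item[(b)] If $0\le g\le1$ and $g=1$ on $U$, then
$$
\omega(g\circ F_k-g)\ge m_k\big(\Phi_k^-\,(\one_U\circ F_k)-\Phi_k^+\,(g\circ F_k)\big)-\frac{\log(N+1)}{N}.
$$
\item[(c)] Relative to $F_k$, the measure $\omega$ is $u$-homogeneous and $\omega'$ is $s$-homogeneous, both with defect $C$.
\item[(d)] There is a coupling $\pi$ of $\omega$ and $\omega'$, carried by pairs of points in the same fiber, such that $\int d(u,v)\,d\pi\le C\vep^{1/2}$.
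\end{enumerate}
\end{proposition}

We begin with the construction of $\omega$. Choose $\xi_0$ at random with law $\mu\ltimes\ell$, and let $\EE$ denote expectation. Put
$$
\xi_n=(x_n,u_n)=F_k^n(\xi_0)\quand S_n=\sum_{j<n}\Phi_k(\xi_j).
$$
For $0\le n<b\le N$, consider the interval, possibly empty,
$$
\Lambda_{n,b}=\{t\in\RR: S_b\le t<S_j\text{ for all }n\le j<b\}.
$$
It consists of the levels below $S_n$ that are first reached at time $b$. For fixed $n$ these intervals are pairwise disjoint. For fixed $b$ they increase with $n$, up to $\Lambda_{b-1,b}$, whose length is $\Phi_k^-(\xi_{b-1})$. Define
$$
w_{n,b}=\one_U(\xi_b)\,|\Lambda_{n,b}|,\qquad
W_n=\sum_{n<b\le N}w_{n,b},\qquad
\omega(g)=\frac1N\sum_{n=0}^{N-1}\EE\big[W_n\,g(\xi_n)\big].
$$

By \eqref{eq.mobius}, two infinitely close directions at $\xi_n$ have separated by the factor $e^{2(S_n-S_b)}$ at time $b$. So $2W_n$ is the energy $-\log d$ that such a pair is going to lose, counting only the new minima attained inside $U$. This is a logarithmic substitute for the energy $d^{-\delta}$ of \cite{MV}.

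\begin{proof}[Proof of (a) and (b)]
The sets $\Lambda_{n+1,b}\setminus\Lambda_{n,b}$, for $b>n+1$, are disjoint subsets of $[S_n,S_{n+1})$. Therefore
\begin{equation}\label{eq.increments}
\one_U(\xi_{n+1})\,\Phi_k^-(\xi_n)-\Phi_k^+(\xi_n)\le W_n-W_{n+1}\le\Phi_k^-(\xi_n).
\end{equation}
Moreover, $W_0\le\max_{0\le n\le N}(-S_n)\le CN$. By \eqref{eq.mobius} we have $\EE[e^{-4S_n}]=1$ for each $n$. So $\EE[e^{4W_0}]\le N+1$, and hence $\EE[W_0]\le\log(N+1)$. Since $W_N=0$, summation by parts gives
$$
\omega(g\circ F_k-g)=\frac1N\sum_{n=0}^{N-1}\EE\big[(W_n-W_{n+1})\,g(\xi_{n+1})\big]-\frac1N\EE\big[W_0\,g(\xi_0)\big].
$$
Both claims now follow from \eqref{eq.increments}.
\end{proof}

The measure $\omega'$ is obtained by running the same pieces of orbit backwards, from a new random direction close to $L$. Let $G_x:V_x\to V_x$ be the identity on $L_x$ and multiplication by $\vep$ on $L_x^\perp$, and let $\eta_x=(G_x)_*\ell_x$.

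\begin{lemma}\label{l.eta}
The measure vector $\eta$ is $s$-regular for $A_k$, with constant independent of $\vep$ and $k$. For every $(x,u)\in U$ and every isomorphism $B:V_x\to V_y$,
$$
\int d(Bu,Bv)\,d\eta_x(v)\le C\vep^{1/2}e^{-\Phi_B(u)}.
$$
\end{lemma}

\begin{proof}
Let $y\in W^s_k(x,1)$ and write $H^s_{k,x,y}$ in orthonormal bases adapted to $L\oplus L^\perp$. By \eqref{eq.almost}, the entry from $L_x$ to $L_y^\perp$ is $O(\vep)$. So $G_y^{-1}H^s_{k,x,y}G_x$ has bounded entries, and its determinant is bounded away from zero. Its Jacobian on the projective line is then bounded from above and below, which proves regularity.

Next, we have $\eta_x\le\vep^{-2}\ell_x$ and $\eta_x\{v:d(v,L_x)>t\}\le\vep^2/t^2$. By the first inequality and \eqref{eq.mobius}, the norm of $e^{-\Phi_B}$ in $L^4(\eta_x)$ is at most $\vep^{-1/2}$. By the second, the norm of $d(u,\cdot)$ in $L^{4/3}(\eta_x)$ is at most $C\vep$. The estimate follows from \eqref{eq.mobius} and H\"older's inequality.
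\end{proof}

Define a measure $\pi$ on pairs by
$$
\pi(\Psi)=\frac1N\sum_{0\le n<b\le N}\EE\Big[w_{n,b}\int\Psi\big(\xi_n,F_k^{n-b}(x_b,v)\big)\,d\eta_{x_b}(v)\Big].
$$
Its first marginal is $\omega$. Let $\omega'$ be its second marginal.

\begin{proof}[Proof of (c) and (d)]
Put $W_{-1}=0$ and, for $0\le a\le n\le N$,
$$
v_{a,n}=\min_{a\le j\le n}W_j-\min_{a-1\le j\le n}W_j=\Big(\min_{a\le j\le n}W_j-W_{a-1}\Big)^+.
$$
Then $W_n=\sum_{a\le n}v_{a,n}$, and $v_{a,n}$ is non-increasing in $n$. By \eqref{eq.increments}, we have $v_{a,n}\le C$ for $a\ge1$, and we know that $v_{0,n}\le CN$. The law of $\xi_a$ is given by a $u$-regular measure vector, and $\xi_a$ determines the whole orbit. So Proposition~\ref{p.stopped} applies to each measure $g\mapsto\sum_{n\ge a}\EE[v_{a,n}\,g(\xi_n)]$. The defects add up to at most $CN$. Dividing by $N$ gives the claim about $\omega$.

Now let $\bar w_{n,b}(y)=\EE(w_{n,b}\mid x_b=y)$. Since $x_b$ has law $\mu$,
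$$
\omega'=\frac1N\sum_{b=1}^N\sum_{i=1}^b(F_k^{-i})_*\big(\bar w_{b-i,b}\,(\mu\ltimes\eta)\big).
$$
For fixed $b$, the weights are bounded by $C$ and non-increasing in $i$. By Lemma~\ref{l.eta} and Proposition~\ref{p.stopped}, each inner sum is $s$-homogeneous with defect $C$. Hence so is $\omega'$.

Finally, apply Lemma~\ref{l.eta} to $B=A_k^{b-n}(x_n)^{-1}$ and $u=u_b$, for which $\Phi_B(u)=S_n-S_b$. This gives
$$
\int d(u,v)\,d\pi\le\frac{C\vep^{1/2}}N\sum_{n=0}^{N-1}\EE\Big[\sum_{b>n}|\Lambda_{n,b}|\,e^{S_b-S_n}\Big].
$$
The intervals $\Lambda_{n,b}\subset[S_b,S_n)$ are disjoint, so the inner sum is at most $\int_{-\infty}^{S_n}e^{t-S_n}\,dt=1$. This proves (d), and completes the proof of Proposition~\ref{p.energy}.
\end{proof}

\section{Blowing up the repeller}\label{s.blowup}

We now prove Theorem~\ref{t.key}. The errors in Proposition~\ref{p.energy} are bounded, but not small. We make them negligible by adding up the energy over a long range of distances to $L$.

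For $j>0$ let $\chi_j=\chi(\tau-j)$, with value $1$ on the graph of $L$. These are continuous functions on $\PP(V)$, and they decrease to the indicator function of that graph as $j\to\infty$. By Proposition~\ref{p.L},
$$
\lim_{J\to\infty}\lim_{k\to\infty}m_k\big(\Phi_k^-\,(\chi_{4J}\circ F_k)-\Phi_k^+\,(\chi_J\circ F_k)\big)=-\kappa\int\Phi(x,L_x)\,d\mu(x)=\kappa\lambda.
$$
For each large integer $J$, take $\vep=e^{-4J}$. Then $\chi_{4J}\le\one_U\le\chi_j\le\chi_J$ for $j\in[J,2J]$. So we may choose $k=k(J)\ge J$ such that \eqref{eq.almost} holds and, by Proposition~\ref{p.energy}(b), the corresponding measure $\omega_J$ satisfies
\begin{equation}\label{eq.inflow}
\omega_J(\chi_j\circ F_k-\chi_j)\ge\kappa\lambda/2\quad\text{for all }j\in[J,2J].
\end{equation}
Let $\omega_J'$ be the measure coupled to $\omega_J$. From now on $k=k(J)$, and all limits are taken as $J\to\infty$.

Let $p_j(x,v)=(x,\tau(x,v)-j)$. For $g\in C_c(\hat M)$, define
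$$
T_Jg=\int_J^{2J}g\circ p_j\,dj\quand\hat\omega_J(g)=\omega_J(T_Jg),
$$
where $g\circ p_j=0$ on the graph of $L$. The function $T_Jg=\int_{\tau-2J}^{\tau-J}g(x,t)\,dt$ is continuous and bounded independently of $J$. Its derivative in $\tau$ is bounded, and it vanishes for $\tau\ge2J+O(1)$. So its Lipschitz constant along the fibers is $O(e^{2J})=O(\vep^{-1/2})$. By Proposition~\ref{p.energy}(d),
\begin{equation}\label{eq.same}
\omega_J'(T_Jg)=\hat\omega_J(g)+O(1).
\end{equation}
Here and below, $O(1)$ may depend on the test functions but not on $J$.

For non-negative $g,h\in C_c(\hat M)$, write $g\prec h$ if $g<h$ on $\supp g$.

\begin{lemma}\label{l.transfer}
There is $C$ such that, for all non-negative $g,h\in C_c(\hat M)$ and $*\in\{s,u\}$:
\begin{enumerate}
\item[(a)] if $g\prec h\circ\hat F$ or $g\prec h\circ\hat F^{-1}$, then $\hat\omega_J(g)\le\hat\omega_J(h)+O(1)$;
\item[(b)] if $g\prec\cI^*_rh$, then $\hat\omega_J(g)\le C\hat\omega_J(h)+O(1)$;
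\item[(c)] if $\cI^*_Rg\prec h$, then $\hat\omega_J(g)\le C\hat\omega_J(h)+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B:V_x\to V_y$ be as in \eqref{eq.almost}. By \eqref{eq.mobius},
\begin{equation}\label{eq.distance}
\big|d(Bv,L_y)-d(v,L_x)\,e^{-\Phi_B(v)-\Phi_B(L_x)}\big|\le e^{-4J}.
\end{equation}
Consequently, whenever $J/2\le\tau(x,v)\le3J$,
$$
\tau(y,Bv)=\tau(x,v)+2\Phi_B(L_x)+O(e^{-J/2}).
$$
Recall that $f_k$, $A_k$, the local leaves and the holonomies all converge. So, over any compact subset of $\hat M$, the map $p_j$ sends the dynamics and the lifted leaf balls of $F_k$ to those of $\hat F$, up to errors that go to zero uniformly in $j\in[J,2J]$. It follows that, for non-negative $g\in C_c(\hat M)$ and $\rho\in\{r,R\}$, the differences
$$
(g\circ p_j)\circ F_k^{\pm1}-(g\circ\hat F^{\pm1})\circ p_j
\quand
\cI^*_\rho(g\circ p_j)-(\cI^*_\rho g)\circ p_j
$$
go to zero uniformly. Here the operators on $\PP(V)$ are those of $F_k$. For large $J$, these differences vanish outside the preimage under $p_j$ of any given neighborhood of $\supp(g\circ\hat F^{\pm1})$ and $\supp\cI^*_\rho g$, respectively. (The latter support is the set of points whose closed leaf ball of radius $\rho$ meets $\supp g$.) For the same reason, if $g\prec h$ then there is $\delta>0$ such that $(g\circ p_j)^\delta\le h\circ p_j$ for all large $J$.

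In case (a), these observations give $T_Jg\le(T_Jh)\circ F_k^{\pm1}$ for large $J$. The claim follows from Proposition~\ref{p.energy}(a).

In case (b), choose $h'\prec h$ such that $g\prec\cI^*_rh'$. Then, for some $\delta$ and all large $J$,
$$
T_Jg\le\cI^*_rT_Jh'\quand(T_Jh')^\delta\le T_Jh.
$$
In case (c), choose $g'\succ g$ such that $\cI^*_Rg'\prec h$. Then
$$
(T_Jg)^\delta\le T_Jg'\quand\cI^*_RT_Jg'\le T_Jh.
$$
All these functions are bounded independently of $J$. For $*=u$, both claims follow from the inequalities \eqref{eq.defect} for $\omega_J$. For $*=s$, they follow from the same inequalities for $\omega'_J$, together with \eqref{eq.same}.
\end{proof}

By \eqref{eq.distance}, there is $T>1+\max|\varphi|$ such that $\chi_j\circ F_k-\chi_j$ vanishes where $|\tau-j|\ge T$, for all large $J$ and all $j\in[J,2J]$. Fix a non-negative $h_0\in C_c(\hat M)$ equal to $1$ on $M\times[-T,T]$. As in the previous proof,
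$$
\chi_j\circ F_k-\chi_j\le\big(\chi\circ\hat F-\chi+o(1)\,h_0\big)\circ p_j
$$
uniformly in $j$. Put $a_J=\hat\omega_J(h_0)$. Integrating \eqref{eq.inflow} over $j$, we obtain
\begin{equation}\label{eq.totalflux}
\hat\omega_J(\chi\circ\hat F-\chi)+o(1)\,a_J\ge\kappa\lambda J/2.
\end{equation}
Since $\chi\circ\hat F-\chi\le h_0$, this implies that $a_J\to\infty$.

\begin{lemma}\label{l.bounded}
The measures $\hat\omega_J/a_J$ are uniformly bounded on every compact subset of $\hat M$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of points that have a neighborhood on which these measures are uniformly bounded. It contains $M\times[-T,T]$. Given $z\in Z$, take a continuous $h\ge0$ with compact support in such a neighborhood and $h(z)>0$. For any $z'\in W^*(z,r/2)$ we have $\cI^*_rh(z')>0$, so there is $g\prec\cI_r^*h$ with $g(z')>0$. By Lemma~\ref{l.transfer}(b), $z'\in Z$. Thus $Z$ is a union of lifted stable leaves and also a union of lifted unstable leaves. In the same way, Lemma~\ref{l.transfer}(a) shows that $\hat F(Z)=Z$.

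If $x$ is typical, the orbit of any point $(x,t)$ meets $M\times[-T,T]$, because $T>\max|\varphi|$. So $\{x\}\times\RR\subset Z$. By accessibility, every point of $\hat M$ is joined to $\{x\}\times\RR$ by a finite chain of lifted leaves. Therefore $Z=\hat M$.
\end{proof}

By Lemma~\ref{l.bounded}, a subsequence of $\hat\omega_J/a_J$ converges on $C_c(\hat M)$ to a Radon measure $\hat\omega$. It is not zero, since $\hat\omega(h_0)=1$. As $a_J\to\infty$, it satisfies the three conclusions of Lemma~\ref{l.transfer} without the terms $O(1)$.

Every non-negative function in $C_c(\hat M)$ is a uniform limit of functions $\prec$ it, and also of functions $\succ$ it, with supports in a fixed compact set. So part (a) gives $\hat\omega(h\circ\hat F^{\pm1})\le\hat\omega(h)$ for all $h\ge0$, which means that $\hat\omega$ is $\hat F$-invariant. Parts (b) and (c) give the two inequalities in \eqref{eq.homogeneous}. Finally, dividing \eqref{eq.totalflux} by $a_J$ yields $\hat\omega(\chi\circ\hat F-\chi)\ge0$. This proves Theorem~\ref{t.key}, and with it Theorems~\ref{t.A} and~\ref{t.B}.

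\begin{thebibliography}{99}
\bibitem{Fre} D. Freedman, \emph{Another note on the Borel--Cantelli lemma and the strong law, with the Poisson approximation as a by-product}, Ann. Probab. 1 (1973).
\end{thebibliography}

\end{document}
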